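# Kinetic equation and diffusion in a dense gas of sine-Gordon solitons and breathers

Claude

*Autonomous unpublished manuscript*

**Abstract**

We derive the kinetics of a dense gas of solitons, antisolitons and breathers directly from the sine-Gordon equation. The gas is an exact solution with Poisson distributed scattering data, containing of order $N$ excitations on a length of order $N$. It may be inhomogeneous and have any density below the condensation limit. No collision hypothesis is made. We prove that, as $N\to\infty$, the distribution function obeys El's kinetic equation at all macroscopic times, and that its fluctuations and those of individual trajectories are Gaussian. In a homogeneous region the displacement of an excitation is Brownian, with an explicit diffusion coefficient. We also calculate the mean energy-momentum tensor through the diffusive order $1/N$. The same proofs apply to the Korteweg–de Vries soliton gas.

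## 1. INTRODUCTION

Two solitons of an integrable equation leave a collision with their velocities intact and their positions shifted. Zakharov [1] obtained a kinetic equation for a rarefied gas by adding up these shifts. Baryakhtar, Baryakhtar and Economou [2] included their randomness in the sine-Gordon (SG) model. They postulated Boltzmann collision integrals at low density and found entropy production and the diffusion coefficient

$$\mathcal D=\tfrac12\int |v_{\rm rel}|\,(\Delta x)^2\rho , \tag{1.1}$$

where $\rho$ is the distribution function of the collision partners and $\Delta x$ is the shift.

A kinetic equation for finite density was proposed by El [3]. It is also the basic equation of generalized hydrodynamics [4], which has been worked out for the classical SG model in [5]. That theory predicts that the velocities and shifts in (1.1) are replaced by renormalized, or "dressed", ones [6]. It was later found that long-range correlations alter the equations at diffusive order [7]. For wave equations, all these results rest on hydrodynamic or modulation hypotheses.

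Proofs are available for some particle and lattice systems, such as hard rods and the box-ball automaton [8]. For the Toda lattice, Aggarwal and Nicoletti proved a hydrodynamic limit [9], and Gaussian fluctuations at thermal equilibrium with sufficiently small density [10]. For wave equations there are rigorous results on condensate-type gases, whose norming constants are smooth functions of the eigenvalues [11]. The work closest to ours is that of Doyon [12], who constructed soliton positions in a Korteweg–de Vries (KdV) gas and showed that they describe the conserved densities. The proof of the kinetic equation is left open there and in [13].

In this paper we prove the following for the SG equation.

1. The kinetic equation holds at every density below condensation, and the fluctuations around its inhomogeneous solutions are Gaussian (Theorem 1).
2. Each excitation is localized on a trajectory with Gaussian fluctuations. The finite-density form of (1.1) follows (Theorem 2).
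3. The mean energy-momentum tensor has an explicit correction of order $1/N$ (Theorem 3).

The kinetic equation and the diffusion coefficient agree with the predictions of [3,6]. To our knowledge neither had been derived from a wave equation for a dense random gas, and the formula of Theorem 3 is new. We do not treat phonons, thermal states, or the diffusion of breather phases.

Following Lax and Levermore [14], we replace the tau function by its largest term. Here the terms are complex and can cancel, and far greater accuracy is needed than in [14]. Sections 4 and 5 deal with these two difficulties.

## 2. ELEMENTARY EXCITATIONS AND THEIR GAS

We consider

$$\varphi_{t't'}-\varphi_{x'x'}+\sin\varphi=0,\qquad (x',t')=(Nx,Nt). \tag{2.1}$$

An excitation has a complex rapidity $\zeta=\theta+i\kappa$ and a real parameter $y$. If $\kappa=0$, it is a soliton or antisoliton and carries a sign $\epsilon$. If $0<\kappa<\pi/2$, it is a breather with rest frequency $\sin\kappa$ and carries a phase $\chi$. The elements of the set $[\zeta]=\{\zeta,\bar\zeta\}$ are called its *sites*, and their number is $d\in\{1,2\}$. Its energy and momentum are $8E$ and $8P$, where

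$$E(\zeta)=\sum_{a\in[\zeta]}\cosh a,\qquad P(\zeta)=\sum_{a\in[\zeta]}\sinh a .$$

We put $p=xE-tP$.

*Exact solutions.* Give the sites the amplitudes

$$A_\zeta=\epsilon\, e^{N(x\cosh\zeta-t\sinh\zeta-y)}\quad(\kappa=0),$$

$$A_\zeta=\overline{A_{\bar\zeta}}=e^{i\chi}\cot\kappa\; e^{N(x\cosh\zeta-t\sinh\zeta-y/2)}\quad(\kappa>0).$$

Hirota's solution [15] is $\varphi=4\arg\tau$, with

$$\tau=\sum_{\sigma}\prod_a(iA_a)^{\sigma_a}\prod_{a<b}\Big(\tanh^2\frac{a-b}2\Big)^{\sigma_a\sigma_b}. \tag{2.2}$$

The sum runs over all configurations $\sigma_a\in\{0,1\}$ of the sites. The bilinear equation of [15] reads

$$(\partial_{x'}^2-\partial_{t'}^2)\ln\tau=\tfrac14(1-e^{-i\varphi}). \tag{2.3}$$

Put $k_a=e^a$. By Cauchy's determinant formula, $\tau=\det(1+i\mathcal H)$, where $\mathcal H$ has the real symmetric kernel $\sum_a2k_aA_ae^{-k_a(s+s')}$ on $L^2(0,\infty)$. Hence $|\tau|\ge1$.

Let $\partial_\pm=\partial_{x'}\pm\partial_{t'}$. By (2.1) and (2.3), the quantity $(\partial_\pm\varphi)^2-8\partial_\pm^2\ln|\tau|$ is annihilated by $\partial_\mp$. It vanishes at the left end of every light ray, so it is zero. The energy density, momentum density and stress of the field are therefore

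$$(\mathcal E,\mathcal P,\Pi)=8N^{-2}\,(\partial_x^2,\,-\partial_x\partial_t,\,\partial_t^2)\ln|\tau| . \tag{2.4}$$

*Location of an excitation.* We define the part of excitation $j$ lying to the left of $x$ by

$$q_j(x,t)=-N^{-1}\,\partial\ln|\tau|/\partial y_j . \tag{2.5}$$

It tends to $0$ as $x\to-\infty$ and to $1$ as $x\to+\infty$. For an isolated soliton it is the fraction of the energy to the left of $x$. For KdV its spatial derivative is the squared normalized eigenfunction, which is the soliton density used in [13].

*The gas.* Let $\Gamma$ be a compact subset of $\mathbb R\cup\{\kappa_0\le\operatorname{Im}\zeta\le\pi/2-\kappa_0\}$, where $\kappa_0>0$. Let $\lambda$ be a finite measure on $\Gamma$ that gives mass at most $Cr$ to every disc of radius $r$. Length on segments and area are examples. Let $n(\zeta,y)\ge0$ be bounded, compactly supported, and Lipschitz in $y$ uniformly in $\zeta$.

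The pairs $(\zeta_j,y_j)$ form a Poisson process of intensity

$$N\,n(\zeta,y)\,\lambda(d\zeta)\,dy . \tag{2.6}$$

Signs and phases are chosen independently, with arbitrary laws that depend only on $\zeta_j$. The function $n$ need not be small. Constants $C,c>0$ are independent of $N$. Brackets $\langle\cdot,\cdot\rangle$ denote the scalar product in $L^2(\lambda)$, or the integral of a function against a measure.

## 3. COLLISION SHIFTS AND THEIR RENORMALIZATION

Define

$$g(a-b)=-2\ln\Big|\tanh\frac{a-b}2\Big|=2\ln\Big|\frac{k_a+k_b}{k_a-k_b}\Big|,\qquad T(\zeta,\alpha)=\sum_{a\in[\zeta]}\sum_{b\in[\alpha]}g(a-b). \tag{3.1}$$

By (2.2), a complete collision with $\alpha$ shifts $\zeta$ by the distance $T(\zeta,\alpha)/E(\zeta)$. The singularity of $T$ is logarithmic, so

$$\sup_\zeta\int |T(\zeta,\alpha)|^l\lambda(d\alpha)<\infty\quad\text{for every }l\ge1. \tag{3.2}$$

We also write $T$ for the integral operator with this kernel.

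**Lemma 1.** *The operator $T$ is nonnegative on $L^2(\lambda)$. If the sites are at mutual distances at least $r$, where $r<1/2$, then for all real $s_a$*

$$\sum_{a\ne b}g(a-b)s_as_b\ge-C|\ln r|\sum_as_a^2 .$$

*Proof.* A neutral, compactly supported charge distribution in the plane has nonnegative logarithmic energy, provided that energy converges absolutely [16]. The form $\langle f,Tf\rangle$ is the energy of the charges $f\lambda$ at the points $k_a$ together with opposite charges at $-k_a$.

For the second claim we use Onsager's smearing argument [17]. Spread the charges $\pm s_a$ over disjoint circles of radius $cr$ about $\pm k_a$. Their energy is $\sum_{a\neq b}g(a-b)s_as_b+2\sum_a s_a^2\ln(2|k_a|/cr)$. ∎

*Dressing.* For a bounded function $\vartheta\ge0$ on $\Gamma$, Lemma 1 gives

$$(1+T\vartheta)^{-1}=1-T\sqrt\vartheta\,\big(1+\sqrt\vartheta\, T\sqrt\vartheta\big)^{-1}\sqrt\vartheta .$$

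By (3.2) this operator is bounded on the space of bounded Borel functions, with norm controlled by $\sup\vartheta$. Put

$$f^{\rm dr}=(1+T\vartheta)^{-1}f,\qquad T^{\rm dr}=(1+T\vartheta)^{-1}T,\qquad K=T-T^{\rm dr}=T\vartheta T^{\rm dr}. \tag{3.3}$$

Then $f^{\rm dr}=f-T^{\rm dr}\vartheta f$. The kernel $K=(1+T\vartheta)^{-1}T\vartheta T$ is symmetric and bounded, including on the diagonal. It depends on $\vartheta$ in a locally Lipschitz way in the supremum norm.

Let $F(\zeta,Y)=\int_{-\infty}^Yn(\zeta,y)dy$. The macroscopic state is described by the function $Y(\zeta;x,t)$ that solves

$$Y+T\nu=p,\qquad \nu(\zeta)=F(\zeta,Y(\zeta)). \tag{3.4}$$

Equations of this kind were introduced in [18] to integrate generalized hydrodynamics. From now on, dressing is taken with $\vartheta=n(\zeta,Y(\zeta))$.

**Lemma 2.** *Equation (3.4) has a unique bounded solution for every $(x,t)$. Its derivatives $Y_x=E^{\rm dr}$ and $Y_t=-P^{\rm dr}$ are bounded and Lipschitz in $(x,t)$, and $E^{\rm dr}>|P^{\rm dr}|$.*

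*Proof.* The map $Y\mapsto Y+TF(Y)$ is $C^1$ on bounded Borel functions. Its derivative $1+T\vartheta$ has a uniformly bounded inverse, so the map is a diffeomorphism by Hadamard's global inverse theorem. Differentiating (3.4) gives the formulas for the derivatives and their regularity.

For the inequality we use potential theory, as Kuijlaars and Tovbis did for related equations [19]. Let $\mathcal G(k,k')=\ln|(k+\bar k')/(k-k')|$ be the Green function of the right half-plane. Then

$$T(\zeta,\alpha)=2d(\zeta)\sum_{b\in[\alpha]}\mathcal G(e^\zeta,e^b)>0 .$$

Let the measure $\mathfrak m$ place mass $2d(\alpha)\vartheta(\alpha)\lambda(d\alpha)$ at each $e^b$, $b\in[\alpha]$. Replace $\vartheta$ by $s\vartheta$, with $s\ge0$. Then $(E\pm P)^{\rm dr}/d$ extends to a continuous function of $k=e^\zeta$ on the half-plane, satisfying

$$w_s=\operatorname{Re}k^{\pm1}-s\,\mathcal G(w_s\mathfrak m).$$

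Suppose that $w=f-s\mathcal G(w\mathfrak m)$, with $f$ continuous, nonnegative and superharmonic. On the open set $\{w<0\}$ the function $w$ is superharmonic, and its lower limits at the boundary and at infinity are nonnegative. By the minimum principle this set is empty.

This shows first that $w_s\ge0$. Taking $f=\mathcal G(w_s\mathfrak m)$, it then shows that $-\partial_sw_s\ge0$. If $w_s(k)$ vanished for one $s$, it would vanish for all larger $s$, and so for all $s\geq 0$ by analyticity. This contradicts $w_0>0$. ∎

*Renormalized velocity.* Put $\rho=\nu_x=\vartheta E^{\rm dr}$ and $v=P^{\rm dr}/E^{\rm dr}$. Then $|v|<1$ and $\nu_t=-v\rho$. Also $E^{\rm dr}=E-T\rho$ and $P^{\rm dr}=P-T(v\rho)$. Consequently

$$\partial_t\rho+\partial_x(v\rho)=0,\qquad v(\zeta)=\tanh\theta+\int\frac{T(\zeta,\alpha)}{E(\zeta)}\,[v(\zeta)-v(\alpha)]\,\rho(\alpha)\,\lambda(d\alpha). \tag{3.5}$$

This is El's equation for the SG model. Our task is to show that it describes the field.

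Let $\rho_0(\zeta,x)\ge0$ be bounded, compactly supported and uniformly Lipschitz in $x$. Suppose it lies below the condensation limit, that is, $\inf(E-T\rho_0)>0$. Every such $\rho_0$ occurs as an initial value: take $Y_0=xE-T\int_{-\infty}^x\rho_0$ and $n(\zeta,Y_0)=\rho_0/(E-T\rho_0)$.

## 4. PROBABILITY ESTIMATES

An event is *overwhelming* if its complement has probability $O(N^{-l})$ for every $l$. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le N^\varepsilon B$ is overwhelming for every $\varepsilon>0$. The notation $A=O_{\mathbb P}(B)$ means that $A/B$ is bounded in probability. The estimates of Sections 4 and 5 are uniform in $x$, $t$ and any fixed rapidity.

We use two standard facts about Poisson processes [20].

*Mecke formula.* For $G\ge0$,

$$\mathbb E\sum_jG(\zeta_j,y_j;\text{other points})=N\int\mathbb E\,G(\zeta,y;\text{gas})\,n\,\lambda(d\zeta)\,dy .$$

In particular, suppose an estimate is overwhelming, uniformly, for one added excitation. Then it is overwhelming for all members of the gas at once, each taken relative to the others.

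*Poisson sums.* The $l$-th cumulant of $\sum_jf(\zeta_j,y_j)$ is the integral of $f^l$ against the intensity. Suppose the integrals of $|f|^l$ are at most $C_lV$, with $V\ge1$. Then the centred sum has $l$-th absolute moment $O(V^{l/2})$, and so it is $O_\prec(\sqrt V)$.

Two sites lie within distance $r$ of each other with probability $O(N^2r)$. Take $r=e^{-\Lambda}$, where $\Lambda=\ln^2N$. By Lemma 1, on an overwhelming event,

$$|g(a-b)|\le C\Lambda\ \ (a\ne b),\qquad \sum_{a\ne b}g(a-b)s_as_b\ge-C\Lambda\sum_as_a^2 . \tag{4.1}$$

This remains true when one fixed excitation is added.

The next lemma controls the cancellations in (2.2). Like Wegner's estimate for random operators [21], it averages over one random parameter at a time.

**Lemma 3.** *Let $Q$ be a polynomial in the variables $z_j=e^{-Ny_j/d_j}$, of degree at most two in each, with constant term $1$. Its complex coefficients may depend on the rapidities, signs and phases, but not on the $y_j$. Let $M$ be the largest modulus of its monomials. Then*

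$$\mathbb E\,\big|\ln|Q|-\ln M\big|\le C ,$$

*where $C$ depends only on $\lambda(\Gamma)\sup n$.*

*Proof.* Number the excitations in lexicographic order of their rapidities. Expand $Q$ in $z_1,\dots,z_j$ only, and let $M_j$ be the largest modulus of the resulting terms. Then $M_0=|Q|$, and the last $M_j$ equals $M$. As functions of $z=z_j$,

$$M_{j-1}=\|c_0+c_1z+c_2z^2\|,\qquad M_j=\max_l\|c_l\|z^l .$$

Here the vectors $c_l$ do not depend on $y_j$, and the norm is the maximum norm. Vanishing $c_l$ are omitted below. The triangle inequality gives

$$\ln\frac{M_{j-1}}{M_j}\le\sum_{l<l'}\exp\Big(-\Big|\ln\frac{\|c_l\|z^l}{\|c_{l'}\|z^{l'}}\Big|\Big).$$

For a lower bound, choose for each $l$ a component at which $\|c_l\|$ is attained. Let $\pi_l(z)$ be that component of $c_0+c_1z+c_2z^2$. Factorizing $\pi_l$ over its roots $r$ gives

$$M_{j-1}\ge|\pi_l(z)|\ge\|c_l\|z^l\prod_r\frac{\big|z-|r|\big|}{z+|r|}.$$

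Hence $\ln(M_{j-1}/M_j)\ge\sum_r\ln\tanh\big(\frac12|\ln(z/|r|)|\big)$, where the sum runs over at most six nonzero roots.

Both bounds are integrable in $\ln z$, with integrals bounded by an absolute constant. Therefore

$$\int|\ln(M_{j-1}/M_j)|\,dy_j\le C/N .$$

Summing over $j$ by the Mecke formula proves the lemma. ∎

## 5. DOMINANT TERMS OF THE TAU FUNCTION

The term $\sigma$ of (2.2) has modulus $e^{H(\sigma)}$, where

$$H(\sigma)=\sum_a\sigma_a\ln|A_a|-\frac12\sum_{a\ne b}g(a-b)\sigma_a\sigma_b .$$

Let $I(\sigma)$ be the number of breathers with exactly one occupied site. We call $\sigma$ *symmetric* if $I(\sigma)=0$. A symmetric configuration is described by one occupation number $m_j\in\{0,1\}$ for each excitation. The factors $\cot\kappa$ cancel the interaction within each breather, so in this case

$$H=N\sum_jm_j\,(p(\zeta_j)-y_j)-\sum_{j<l}T(\zeta_j,\zeta_l)m_jm_l . \tag{5.1}$$

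*A trial configuration.* Fix $(x,t)$ and an arbitrary $\delta\in(0,1/10)$. Put

$$u_j=N\,(Y(\zeta_j)-y_j),\qquad L=N^{1/2+\delta},\qquad R=N^{1/4+\delta}.$$

In the variables $(\zeta,u)$ the intensity is $n(\zeta,Y-u/N)\lambda(d\zeta)du$, which has bounded density. The region $|u|\le L$ is called the *window*.

The natural first guess is to occupy the excitations with $u_j>0$. This threshold needs a random correction of order $\sqrt N$, which we compute from points outside the window. Define

$$\xi=\sum_{u_j>L}\delta_{\zeta_j}-NF(Y-L/N)\lambda,\qquad Z(\zeta)=\langle T^{\rm dr}(\zeta,\cdot),\xi\rangle .$$

Then

$$Z+T\vartheta Z=T\xi,\qquad \mathbb E|Z(\zeta)|^l+\mathbb E|T\xi(\zeta)|^l\le C_lN^{l/2}. \tag{5.2}$$

Let $\hat Z$ be $Z$ clipped to $[-L,L]$. Let $\sigma^0$ be the symmetric configuration with $m_j=1$ for $u_j>L$, with $m_j=0$ for $u_j<-L$, and with $m_j=\mathbf 1\{u_j>\hat Z(\zeta_j)\}$ in the window. From now on $m_j$ has this meaning. We have

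$$\mu:=\sum_jm_j\delta_{\zeta_j}-N\nu\lambda=\xi+\beta\lambda+\omega,\qquad \beta=N\,[F(Y-\hat Z/N)-F(Y)]. \tag{5.3}$$

Conditionally on the points outside the window, $\omega$ is a centred Poisson measure of intensity at most $CL\lambda$. Moreover $|\beta+\vartheta Z|\le CZ^2/N+C|Z|\mathbf 1\{|Z|>L\}$. By (5.2),

$$\mathbb E\,\|\beta+\vartheta Z\|_{L^2(\lambda)}^l\le C_l . \tag{5.4}$$

Let $f$ be bounded, or let $f=T(\zeta,\cdot)$. Equations (5.3), (5.4) and the identity $f^{\rm dr}=f-T^{\rm dr}\vartheta f$ give

$$\langle f,\mu\rangle=\langle f^{\rm dr},\xi\rangle+O_\prec(\sqrt L)=\Xi_{x,t}[f^{\rm dr}]+O_\prec(\sqrt L), \tag{5.5}$$

where

$$\Xi_{x,t}[f]=\sum_jf(\zeta_j)\,\mathbf 1\{y_j<Y(\zeta_j;x,t)\}-N\langle f,\nu\rangle . \tag{5.6}$$

In particular, by (3.4), for fixed $\zeta$ and all $y$,

$$N(p(\zeta)-y)-\sum_jm_jT(\zeta,\zeta_j)=N(Y(\zeta)-y)-Z(\zeta)+O_\prec(\sqrt L). \tag{5.7}$$

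We now expand about $\sigma^0$. Expansions of the KdV tau function about a chosen subset of solitons were used in [12].

**Lemma 4.** *Let $J(\sigma)$ be the number of sites at which $\sigma$ differs from $\sigma^0$. On an overwhelming event, for all $\sigma$,*

$$H(\sigma)\le H(\sigma^0)+CR^2-RJ(\sigma). \tag{5.8}$$

*Proof.* Reversing the occupation of excitation $j$ lowers $H(\sigma^0)$ by

$$\gamma_j=(2m_j-1)\Big[N(p(\zeta_j)-y_j)-\sum_{l\ne j}m_lT(\zeta_j,\zeta_l)\Big].$$

Adding a point in the window changes neither $Z$ nor the other $m_l$. By (5.2), (5.7) and the Mecke formula, all points in the window therefore satisfy

$$Z(\zeta_j)\prec\sqrt N,\qquad \gamma_j=|u_j-Z(\zeta_j)|+O_\prec(\sqrt L).$$

Given $Z$, the number of them with $|u_j-Z(\zeta_j)|\le4R$ is Poisson with mean at most $CR$.

The first of these estimates shows that $m_l\ne\mathbf 1\{u_l>0\}$ for only $O_\prec(\sqrt N)$ excitations. Replace $m_l$ by this indicator in the sum defining $\gamma_j$. By (4.1), this changes $\gamma_j$ by $O_\prec(\sqrt N)$. The resulting Poisson sum equals $NT\nu(\zeta_j)+O_\prec(\sqrt N)$. Thus $\gamma_j=|u_j|+O_\prec(\sqrt N)\ge L/2$ outside the window.

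Since $\sqrt L=RN^{-\delta/2}$, it is overwhelming that all $\gamma_j\ge-R$ and that at most $CR$ of them are below $3R$.

Expand the quadratic function $H$ in $s=\sigma-\sigma^0$. Because $\sigma^0$ is symmetric, a changed site of excitation $j$ contributes $-\gamma_j/d_j+O(1)$ to the linear part. By (4.1), the quadratic part is at most $C\Lambda$ per changed site. Each changed site thus contributes at most $-R$, apart from $O(R)$ sites that contribute at most $2R$. ∎

Let $\tau[c]$ be (2.2) with $A_a$ replaced by $c_aA_a$. Let $M[c]$ be the largest modulus of its monomials in the $z_j$. Let $H^*$ be the maximum of $H$ over symmetric configurations.

**Lemma 5.** *On an overwhelming event, $0\le H^*-H(\sigma^0)\le CR^2$, and for all complex $c_a$ with $|\ln|c_a||\le C\Lambda$,*

$$\ln M[c]=H^*+\sum_a\sigma^0_a\ln|c_a|+O(\Lambda R). \tag{5.9}$$

*Proof.* The first claim follows from (5.8).

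Next we show that

$$H(\sigma)\le H^*+C\Lambda I(\sigma). \tag{5.10}$$

Split $\sigma=\sigma^++\sigma^-$ into parts even and odd under conjugation of the sites. By conjugation symmetry and (4.1),

$$H(\sigma)=H(\sigma^+)-\tfrac12\sum_{a\neq b}g(a-b)\sigma^-_a\sigma^-_b\le H(\sigma^+)+C\Lambda I .$$

Now fill or empty each half-occupied breather independently, with probability $1/2$. The result is symmetric, and the mean of its $H$ is $H(\sigma^+)+O(I)$. This proves (5.10).

Put $\ell(\sigma)=\sum_a(\sigma_a-\sigma_a^0)\ln|c_a|$. Then $|\ell|\le C\Lambda J$, and also $I\le J$. The monomial containing $\sigma$ collects $2^{I(\sigma)}$ terms of (2.2). Therefore

$$\max_{\sigma\ \rm symmetric}(H+\ell)\le\ln M[c]-\sum_a\sigma_a^0\ln|c_a|\le\max_\sigma\,(H+\ell+I\ln2).$$

The maximum on the right is at least $H(\sigma^0)$, so by (5.8) its maximizer has $J\le CR$. By (5.10) the right side is then at most $H^*+C\Lambda R$. The symmetric maximizer of $H$ also has $J\le CR$, so the left side is at least $H^*-C\Lambda R$. ∎

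**Lemma 6.** *Add an excitation $(\zeta_0,y_0)$ to the gas, and put $f_0=N(Y(\zeta_0)-y_0)-Z(\zeta_0)$. There are a random variable $U\ge0$ with $\mathbb EU\le C$ and an overwhelming event, neither depending on $y_0$, on which*

$$|f_0|\ge8S\quad\Longrightarrow\quad\big|q_0-\mathbf 1\{f_0>0\}\big|\le e^{-R},\qquad\text{where } S=N^\delta R+U. \tag{5.11}$$

*The same holds with $Z(\zeta_0)$ replaced by $\Xi_{x,t}[T^{\rm dr}(\zeta_0,\cdot)]$.*

*Proof.* Write the new tau function as $\sum_{l=0}^d\tau_l$, where $\tau_l$ has degree $l$ in $z_0$ and $\tau_0=\tau$. Then

$$q_0=\frac1d\operatorname{Re}\frac{\sum_l l\,\tau_l}{\sum_l\tau_l}.$$

We have $|\tau_d|=e^{N(p(\zeta_0)-y_0)}|\tau[c]|$, with $c_b=\prod_{a\in[\zeta_0]}\tanh^2\frac{a-b}2$. For a breather, $\tau_1$ is the sum over $a\in[\zeta_0]$ of $iA_a\tau[c^a]$, with $c_b^a=\tanh^2\frac{a-b}2$.

Apply Lemma 3 to $\tau$, $\tau[c]$ and the $\tau[c^a]$, and let $U$ be the sum of the absolute errors. Next apply (5.9). The quantity $H^*$ cancels in the ratios, and (5.7) gives

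$$\big|\ln|\tau_d/\tau_0|-f_0\big|\le S,\qquad \ln|\tau_1/\tau_0|\le f_0/2+S\quad\text{if }d=2 .$$

If $f_0\le-8S$, then $\tau_0$ exceeds each other term in modulus by a factor of at least $e^{2S}$. If $f_0\ge8S$, the same is true of $\tau_d$. This proves (5.11). The last claim follows by using the second form of (5.5). ∎

## 6. KINETIC EQUATION, DIFFUSION AND ENTROPY PRODUCTION

Let $\mathcal W$ be Gaussian white noise with variance measure $n\,\lambda(d\zeta)dy$. The cumulants of $N^{-1/2}\Xi$ of order $l\ge3$ are $O(N^{1-l/2})$. Hence

$$N^{-1/2}\,\Xi_{x,t}[f]\ \longrightarrow\ \int f(\zeta)\,\mathbf 1\{y<Y(\zeta;x,t)\}\,d\mathcal W \tag{6.1}$$

in law, jointly for finitely many points $(x,t)$ and functions $f$ with all moments finite.

**Theorem 1.** *For every $(x,t)$, every bounded Borel function $h$ and every $\varepsilon>0$,*

$$\sum_jh(\zeta_j)\,q_j(x,t)=N\int_{-\infty}^x\langle h,\rho(\cdot\,;x_1,t)\rangle\,dx_1+\Xi_{x,t}[h^{\rm dr}]+O_{\mathbb P}(N^{1/4+\varepsilon}). \tag{6.2}$$

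*Thus the cumulative distribution of the excitations, divided by $N$, converges in probability to that of the solution $\rho$ of (3.5). Its fluctuations are given by (6.1) with $f=h^{\rm dr}$.*

*Proof.* By (5.5), and because $\delta$ is arbitrary, it suffices to show that $\sum_j|q_j-m_j|=O_{\mathbb P}(N^\delta R)$.

Apply Lemma 6 to each excitation $j$, with the others as the gas. On an overwhelming event the indicator in (5.11) equals $m_j$. Indeed, inside the window $Z$ does not depend on $j$, and outside it $|u_j|>L$ while $Z\prec\sqrt N$. The condition $|f_0|<8S$ confines $u_j$ to an interval of length $16S$. By the Mecke formula, the expected number of $j$ with $|q_j-m_j|>e^{-R}$ is at most $CN^\delta R$.

It remains to bound these exceptional $q_j$. Regard $\tau$ as a polynomial in $z=z_j$, with roots $r$. Then

$$q_j=d_j^{-1}\operatorname{Re}\sum_r\frac z{z-r},\qquad |q_j|\le\max_r\big|1-|r|/z\big|^{-1}.$$

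Hence $\int(|q_j|-2)_+^{1/2}dy_j\le C/N$, and so $\mathbb E\sum_j(|q_j|-2)_+^{1/2}\le C$. It follows that $\sum_j(|q_j|-2)_+=O_{\mathbb P}(1)$. ∎

*Motion of a test excitation.* Add a fixed excitation $(\zeta_0,y_0)$, with $\zeta_0\in\Gamma$. By the Mecke formula, this also describes a member of the gas with these parameters. Define its position by

$$X_N(t)=\int_0^\infty\mathbf 1\{q_0<\tfrac12\}\,dx-\int_{-\infty}^0\mathbf 1\{q_0\ge\tfrac12\}\,dx .$$

If $q_0$ crosses $1/2$ only once, $X_N$ is the crossing point.

For fixed $t$, the function $E^{\rm dr}(\zeta_0;x,t)$ is continuous and positive, and it equals $E(\zeta_0)$ for large $|x|$. It therefore has a positive lower bound. The equation $Y(\zeta_0;X(t),t)=y_0$ thus defines a unique trajectory, and $\dot X=v(\zeta_0;X,t)$.

**Theorem 2.** *Fix $t$ and $\varepsilon>0$. With dressing taken at $(X(t),t)$, put*

$$x_*=X(t)+\frac{\Xi_{X(t),t}[T^{\rm dr}(\zeta_0,\cdot)]}{N\,E^{\rm dr}(\zeta_0)} .$$

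*Then $|q_0(x,t)-\mathbf 1\{x>x_*\}|\le e^{-N^{1/4}}$ outside a set of $x$ of length $O_{\mathbb P}(N^{-3/4+\varepsilon})$. Consequently, in the sense of finite-dimensional distributions,*

$$\sqrt N\,(X_N(t)-X(t))\ \longrightarrow\ B(t)=\int\frac{T^{\rm dr}(\zeta_0,\alpha)}{E^{\rm dr}(\zeta_0)}\,\mathbf 1\{y<Y(\alpha;X(t),t)\}\,d\mathcal W . \tag{6.3}$$

*Proof.* Use the second form of Lemma 6 at each $x$. Call $x$ exceptional if the stated bound on $q_0$ fails there.

Suppose first that $|x-X|\le L/N$. Between $X$ and $x$, the kernel $T^{\rm dr}$ changes by $O(L/N)$, and the indicator in (5.6) changes on a strip of width $O(L/N)$ in $y$. The Poisson sum therefore changes by $O_\prec(\sqrt L)$. Since $Y_x$ is Lipschitz and $L^2/N\le\sqrt L$,

$$f_0(x)=NE^{\rm dr}(\zeta_0)\,(x-x_*)+O_\prec(\sqrt L).$$

On an overwhelming event, $x$ can then be exceptional only if $N|x-x_*|\le CN^\delta R$ or $U(x)\ge R$. The second alternative has probability at most $C/R$.

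Suppose next that $L/N<|x-X|\le N^2$. On an overwhelming event, $f_0(x)$ has the sign of $x-x_*$, and $|f_0(x)|\ge cN|x-X|$. Then $x$ can be exceptional only if $U(x)\ge c'N|x-X|$. This has probability at most $C/(N|x-X|)$.

By Fubini's theorem, the expected length of the exceptional set in these two ranges is at most

$$CN^{-1}\big(N^\delta R+L/R+\ln N\big)\le CN^{-3/4+2\delta}.$$

Finally, if $|x-X|>N^2$, all the $\ln|A_a|$ have the same sign and have modulus at least $cN^3$. On the overwhelming event that (4.1) holds and there are $O(N)$ sites, the empty or the full configuration dominates (2.2) for all such $x$. None of them is exceptional.

It follows that $X_N-x_*=O_{\mathbb P}(N^{-3/4+\varepsilon})$, and (6.1) gives (6.3). ∎

The limit (6.3) is an inhomogeneous counterpart of the dressed Lévy–Chentsov field found for the equilibrium Toda lattice in [10].

*Diffusion coefficient.* Suppose that $\rho_0$ does not depend on $x$ for $|x|\le x_0$. The function $\vartheta=n(\zeta,Y)$ is constant along the curves $Y=\text{const}$, whose speed is below $1$. The gas therefore stays homogeneous in the region $|x|+|t|\le x_0$. While the trajectory remains there,

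$$\frac d{dt}Y(\alpha;X(t),t)=E^{\rm dr}(\alpha)\,[v(\zeta_0)-v(\alpha)]$$

is constant in time. The increments of $B$ over disjoint time intervals thus involve disjoint parts of the white noise. Using $\vartheta E^{\rm dr}=\rho$, we conclude that $B(t)-B(0)$ is a Brownian motion of variance $2\mathcal Dt$, with

$$\boxed{\ \mathcal D(\zeta_0)=\frac12\int|v(\zeta_0)-v(\alpha)|\left[\frac{T^{\rm dr}(\zeta_0,\alpha)}{E^{\rm dr}(\zeta_0)}\right]^2\rho(\alpha)\,\lambda(d\alpha).\ } \tag{6.4}$$

This covers solitons and breathers in any mixture. To first order in the density the dressing disappears. Formula (6.4) then takes the form (1.1), with the laboratory relative velocity and the full shift $T/E$.

*Entropy.* The change of variable $x\mapsto Y$ shows that $\iint\rho\,(1-\ln\vartheta)\,d\lambda\,dx$ is constant in time. Equation (3.5) therefore produces no entropy. In a homogeneous region, the limiting Gaussian density $f$ of the *displacement* satisfies, in the original units,

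$$f_{t'}+vf_{x'}=\mathcal Df_{x'x'},\qquad -\frac d{dt'}\int f\ln f\,dx'=\mathcal D\int\frac{f_{x'}^2}f\,dx'>0 .$$

In this sense the spatial diffusion equation and the entropy production of [2] hold at finite density.

They need not hold for the *position* itself, because the initial position is correlated with later collisions. In the homogeneous region, (6.3) shows that $\frac d{dt}\operatorname{Var}B(t)$ is twice the expression (6.4) with the absolute value removed. This is negative when $v(\zeta_0)$ is below all the other velocities.

## 7. TRANSPORT OF ENERGY AND MOMENTUM

In the variables $(x,t)$, diffusion affects mean values at order $1/N$. The estimates of Section 5 are accurate enough to determine this order. Define

$$\Phi=\iint(Y-y)_+\,n\,dy\,d\lambda+\frac12\langle\nu,T\nu\rangle,\qquad \Phi_1=\frac12\int K(\alpha,\alpha)\,\nu(\alpha)\,\lambda(d\alpha), \tag{7.1}$$

with $K$ given by (3.3). By (3.4), $\Phi_x=\langle E,\nu\rangle$ and $\Phi_t=-\langle P,\nu\rangle$.

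**Theorem 3.** *For every $\varepsilon>0$, locally uniformly in $(x,t)$,*

$$\mathbb E\ln|\tau|=N^2\Phi+N\Phi_1+O(N^{1/2+\varepsilon}),\qquad \mathbb E\,\big|\ln|\tau|-N^2\Phi\big|=O(N^{3/2+\varepsilon}). \tag{7.2}$$

*Hence, after integration against any smooth compactly supported function of $(x,t)$, and with errors $O(N^{-3/2+\varepsilon})$,*

$$\begin{aligned}\mathbb E\,\mathcal E&=8\langle E,\rho\rangle+\frac8N\,\partial_x^2\Phi_1,\\ \mathbb E\,\mathcal P&=8\langle P,\rho\rangle-\frac8N\,\partial_x\partial_t\Phi_1,\\ \mathbb E\,\Pi&=8\langle Pv,\rho\rangle+\frac8N\,\partial_t^2\Phi_1 .\end{aligned} \tag{7.3}$$

*The integrated random fields themselves converge in $L^1$ to the leading terms.*

*Proof.* We have $\mathbb E\max_\sigma H(\sigma)^2=O(N^4)$, so complements of overwhelming events contribute negligibly to the expectations below. Lemmas 3 and 5 then give

$$\mathbb E\,\big|\ln|\tau|-H(\sigma^0)\big|\le CR^2 . \tag{7.4}$$

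Substituting $p=Y+T\nu$ in (5.1), we obtain the identity

$$H(\sigma^0)=\sum_jm_ju_j+\frac{N^2}2\langle\nu,T\nu\rangle-\frac12\iint_{\alpha\ne\alpha'}T(\alpha,\alpha')\,\mu(d\alpha)\mu(d\alpha').$$

Condition on the points outside the window and use the Lipschitz property of $n$. By (5.2),

$$\mathbb E\sum_jm_ju_j=\mathbb E\int\lambda(d\zeta)\int_{\hat Z}^\infty u\,n(\zeta,Y-u/N)\,du=N^2\iint(Y-y)_+n\,dy\,d\lambda-\frac12\mathbb E\langle\vartheta Z,Z\rangle+O(\sqrt N).$$

Insert (5.3) in the double integral. The terms containing $\omega$ have conditional mean zero, and the term quadratic in $\xi$ has mean zero, because the diagonal is omitted. By (5.2) and (5.4), the mean of the double integral is therefore

$$\mathbb E\big[-2\langle\vartheta Z,T\xi\rangle+\langle\vartheta Z,T\vartheta Z\rangle\big]+O(\sqrt N).$$

Since $Z+T\vartheta Z=T\xi$, these contributions combine to

$$\mathbb EH(\sigma^0)=N^2\Phi+\tfrac12\,\mathbb E\langle\vartheta Z,T\xi\rangle+O(\sqrt N).$$

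The covariance of $\xi$ and the identity $K=T\vartheta T^{\rm dr}$ give

$$\mathbb E\langle\vartheta Z,T\xi\rangle=N\int K(\alpha,\alpha)\,F(\alpha,Y(\alpha)-L/N)\,\lambda(d\alpha)=2N\Phi_1+O(L).$$

With (7.4), this proves the first part of (7.2).

For the second part, replace $m_j$ by $\mathbf 1\{u_j>0\}$ in (5.1). This alters $O_\prec(\sqrt N)$ occupation numbers, and each alteration changes $H$ by $O_\prec(N)$. What remains is a single and a double Poisson sum, with total mean $N^2\Phi$ and, by (3.2), variance $O(N^3)$.

The remaining statements follow from (2.4) by integration by parts. ∎

To interpret the correction, keep only the lowest order in the density. Then $2\Phi_1$ reduces to $\int E\rho\,\Sigma\,d\lambda$, where

$$\Sigma(\zeta)=\int\Big[\frac{T(\zeta,\alpha)}{E(\zeta)}\Big]^2\nu(\alpha)\,\lambda(d\alpha)$$

is the variance of the position in (6.3). The correction to the energy density is thus the broadening caused by accumulated shifts. It involves the integrated density $\nu$ as well as the local density $\rho$. This agrees with the role of long-range correlations at diffusive order found in [7].

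*The KdV gas.* Take $\Gamma\subset\mathbb R$ and put $E=k=e^\zeta$, $P=k^3$. Replace $iA_a$ in (2.2) by $e^{N(kx-k^3t-y)}$. Then $\psi=2\partial_{x'}^2\ln\tau$ is the multisoliton solution of $\psi_{t'}+6\psi\psi_{x'}+\psi_{x'x'x'}=0$. The kernel $T$ is unchanged, and the proof of Lemma 2 with the harmonic function $\operatorname{Re}k$ gives $E^{\rm dr}>0$. The bound $|v|<1$ is lost, but the proofs of the theorems do not use it. Theorems 1 and 2 and formula (7.2) therefore hold for KdV. In particular, the gas (2.6) obeys El's original equation, which is (3.5) with $k^2$ in place of $\tanh\theta$.

## References

1. V. E. Zakharov, Sov. Phys. JETP 33, 538 (1971).
2. I. V. Baryakhtar, V. G. Baryakhtar and E. N. Economou, Kinetic and transport equations for localized excitations in Sine-Gordon model, arXiv:solv-int/9904010.
3. G. A. El, Phys. Lett. A 311, 374 (2003); G. A. El and A. M. Kamchatnov, Phys. Rev. Lett. 95, 204101 (2005).
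4. O. A. Castro-Alvaredo, B. Doyon and T. Yoshimura, Phys. Rev. X 6, 041065 (2016); B. Bertini, M. Collura, J. De Nardis and M. Fagotti, Phys. Rev. Lett. 117, 207201 (2016).
5. R. Koch and A. Bastianello, Exact thermodynamics and transport in the classical sine-Gordon model, arXiv:2303.16932.
6. J. De Nardis, D. Bernard and B. Doyon, Phys. Rev. Lett. 121, 160603 (2018); S. Gopalakrishnan, D. A. Huse, V. Khemani and R. Vasseur, Phys. Rev. B 98, 220303 (2018).
7. F. Hübner, L. Biagetti, J. De Nardis and B. Doyon, Phys. Rev. Lett. 134, 187101 (2025); SciPost Phys. Core 9, 010 (2026).
8. C. Boldrighini, R. L. Dobrushin and Yu. M. Sukhov, J. Stat. Phys. 31, 577 (1983); D. A. Croydon and M. Sasada, Commun. Math. Phys. 383, 427 (2021).
9. A. Aggarwal and M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.
10. A. Aggarwal and M. Nicoletti, Fluctuations for the Toda lattice, arXiv:2604.14346.
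11. M. Girotti, T. Grava, R. Jenkins, K. T.-R. McLaughlin and A. Minakov, Commun. Pure Appl. Math. 76, 3233 (2023); M. Girotti, T. Grava, K. T.-R. McLaughlin and J. Najnudel, arXiv:2411.17036.
12. B. Doyon, Where solitons are in a KdV soliton gas, arXiv:2605.18093.
13. T. Bonnemain, F. Copie, P. Suret and S. Randoux, Exact charge, current, and velocity fields of interacting Korteweg–de Vries solitons, arXiv:2606.02043.
14. P. D. Lax and C. D. Levermore, Commun. Pure Appl. Math. 36, 253 (1983).
15. R. Hirota, J. Phys. Soc. Jpn. 33, 1459 (1972); The Direct Method in Soliton Theory (Cambridge University Press, 2004).
16. E. B. Saff and V. Totik, Logarithmic Potentials with External Fields (Springer, 1997), Chapter I.
17. L. Onsager, J. Phys. Chem. 43, 189 (1939).
18. B. Doyon, H. Spohn and T. Yoshimura, Nucl. Phys. B 926, 570 (2018); F. Hübner and B. Doyon, arXiv:2406.18322 and arXiv:2411.04922.
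19. A. Kuijlaars and A. Tovbis, Nonlinearity 34, 7227 (2021).
20. G. Last and M. Penrose, Lectures on the Poisson Process (Cambridge University Press, 2017).
21. F. Wegner, Z. Phys. B 44, 9 (1981).
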